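\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem*{notation}{\bf Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sa}{\mathsf a}
\newcommand{\dist}{\operatorname{dist}}

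\title{\textbf{Inertial manifolds for the two-dimensional Navier-Stokes equations with a generic force}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Navier-Stokes equations in a two-dimensional periodic square, with arbitrary viscosity and a time-independent body force. We prove that they have an inertial manifold for an open and dense set of forces in $H^{-\varsigma}$, for each $0<\varsigma\le1$. The equations are not modified and the force need not be small. For these forces the attractor is a Lipschitz graph over finitely many Fourier modes, and its dynamics is that of a Lipschitz system of ordinary differential equations. In place of a spectral gap we use an exponential dichotomy, which is created by a small high-frequency change of the force.
\end{abstract}
\tableofcontents

\section{Introduction}

This paper concerns the long-time regime of a viscous incompressible fluid in the plane. The velocity $\mathbf u$, the pressure $p$ and the body force $\mathbf f$ obey the Navier-Stokes equations (NSE)
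\begin{equation}\label{nse}
\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u-\nu\Delta\mathbf u=-\nabla p+\mathbf f,\qquad \operatorname{div}\mathbf u=0 .
\end{equation}
All fields have the same period in both variables and zero average, and $\mathbf f$ is divergence-free. Scaling lets us take the period $2\pi$ and $\nu=1$.

For potential forces, Foias and Saut \cite{FS} described each solution by an asymptotic expansion in decaying exponentials. Cao and Hoang \cite{CH} treated, in three dimensions, forces that decay along a general system of functions, and obtained an expansion that depends on the force alone. When the force does not decay, the limiting regime is a global attractor, which such expansions cannot describe. Foias, Sell and Temam \cite{FST} proposed to describe it by an \emph{inertial manifold}: a finite-dimensional invariant Lipschitz manifold that attracts all solutions exponentially.

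Whether the two-dimensional NSE have such a manifold is a well-known open problem \cite{Rob,Zel}. The spectral gap condition of \cite{FST} fails, and the spatial averaging of \cite{MS} does not handle the derivative in the nonlinearity. Without a gap, abstract parabolic equations may have no inertial manifold \cite{EKZ}. The argument of \cite{Kw} is incorrect \cite{KZ2}. A construction on the torus was announced in \cite{LS}, but the problem is still regarded as open in \cite{IKX}. In that recent paper Ingimarson, Kukavica and Xu solve it on the sphere, where the gaps are as large as the advection. On the torus they are far smaller.

We prove (Theorem \ref{main}) that
\begin{center}
\emph{the forces for which \eqref{nse} has an inertial manifold contain\\ an open dense subset of $H^{-\varsigma}$, for every $0<\varsigma\le1$.}
\end{center}
The case $\varsigma=1$ is the natural class of forces for finite energy solutions. We do not obtain every force, nor density in the $L^2$ norm, nor a useful bound for the dimension.

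Here is the idea. We look for an exponential dichotomy of the linearized NSE at a rate $\lambda\sim N^2$. At frequency $N$, multiplication by a function $e^\Phi$ removes the advection, as in the one-dimensional works \cite{Ku,KZ1}. This fails for waves that travel almost along a closed geodesic, in the resonance zones of periodic spectral theory \cite{HiS,Par}. Such waves see a shear flow that amplifies them in some places and damps them in others, so the operator is exponentially far from normal. Tiny random perturbations are known to rearrange such spectra \cite{HaS}. We use a tiny designed perturbation. It reflects each of these waves into a partner crossing the shear in the opposite direction. The pair solves a $2\times2$ system whose Floquet determinant cannot vanish, \emph{whatever the shear}. A second, larger perturbation displaces the few eigenvalues that are very close to $\lambda$. It is this one that costs us density in $L^2$.

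The sections are arranged as follows. Section \ref{s2} gives the functional setting and a linear criterion for inertial manifolds. Section \ref{s3} contains estimates for the flows on the attractor and for the $2\times2$ system. Section \ref{s4} selects $\lambda$ and the force. Section \ref{s5} inverts the linearized NSE. The main theorem and its applications are in Section \ref{s6}. Appendix \ref{app} proves the criterion.

\section{Functional setting and basic facts for the NSE}\label{s2}

We use the usual spaces $H$, $V$, $V'$, the Stokes operator $A$ and the bilinear map $B$ \cite{CF}. Put $H^r=D(A^{r/2})$, so that $V'=H^{-1}$, and let $P_n$ be the projection on the modes $|k|\le n$. For $f\in V'$, the equation
\begin{equation}\label{fnse}
u'+Au+B(u,u)=f
\end{equation}
generates a smooth semiflow $S(t)$ on $E=H^{1/2}$, and solutions with data in $H$ enter $E$ at once. The global attractor $\cA$ is compact, connected and upper semicontinuous in $f$, and $S(t)$ is a flow on it.

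\begin{definition}
An inertial manifold is a finite-dimensional Lipschitz submanifold $\cM\supset\cA$ of $E$ that is positively invariant and attracts every solution at a fixed exponential rate.
\end{definition}

Let $u_1,u_2$ be solutions on $\cA$ and $u=(u_1+u_2)/2$. Then $e^{\lambda t}(u_1-u_2)$ solves
\begin{equation}\label{lin}
w'+Aw+B(u,w)+B(w,u)=\lambda w .
\end{equation}

\begin{condition}\label{cond}
There is $\lambda>0$ such that, for all $u_1,u_2$ on $\cA$, neither \eqref{lin} nor its adjoint has a nonzero solution bounded on $\R$.
\end{condition}

\begin{proposition}\label{crit}
The forces satisfying Condition \ref{cond} form an open subset $\mathcal O$ of $V'$. Each of them admits an inertial manifold.
\end{proposition}

The proof is in Appendix \ref{app}. In terms of vorticity, \eqref{lin} is $\cD w=0$, where
\[
\cD=\partial_t-\Delta-\lambda+\cB(u),\qquad \cB(u)w=u\cdot\nabla w+\nabla^\perp\Delta^{-1}w\cdot\nabla\operatorname{curl}u .
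\]

\begin{notation}
Fix $\varsigma\in(0,1/2)$ and a trigonometric polynomial $f_*\in H$. With $c_0$ from \eqref{type} below, take $\beta=\min\{\varsigma/20,10^{-3}\}$, then $\gamma\ll\min\{\beta,c_0\}$, then $\delta\ll\gamma$. For large $N$ put
\[
\mu=N^\beta,\quad Q=N^{1/3+\beta},\quad L=N^\delta,\quad \ve=e^{-L},\quad \eta_0=N^{1/2}\log^{-3}N,\quad\theta_0=L^{-1/2}.
\]
Constants $c,C$ do not depend on $N$. Exponents in $L^C$ and $N^{C\gamma}$ are also independent of $\gamma$ and $\delta$. We write $x\lesssim y$ if $|x|\le y\log^CN$, and $x\asymp y$ if $x/y$ lies between two positive constants.
\end{notation}

\section{Large-time estimates}\label{s3}

\subsection{The NSE}

Let $\|f-f_*\|_{H^{-\varsigma}}\le1$. The time analyticity argument of \cite{FT}, applied to $u-A^{-1}f$, shows that for solutions on $\cA$ this function is holomorphic and bounded in $D(A)$ on a fixed strip around $\R$. On that strip put
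\[
\|u\|_\sigma=\sum_{p}e^{\sigma|p|}\sup_t|\hat u(p,t)| .
\]
The Fourier coefficients of $u\otimes u$ are $O(|p|^{-3/2})$. Duhamel's formula therefore gives $\|u\|_0+\|A^{-1}f\|_0\le R_0$, uniformly in $f$ and $u$. Moreover,
\begin{equation}\label{slave}
u=P_nu+(I-P_n)A^{-1}f+\tfrac12\cI(u,u),
\end{equation}
where $\cI(u,v)=-(\partial_t+A)^{-1}(I-P_n)(B(u,v)+B(v,u))$. The $p$-th coefficient of $\cI$ gains the factor $1/|p|$, so $\|\cI(u,v)\|_\sigma\le Cn^{-1}\|u\|_\sigma\|v\|_\sigma$. Fix $n\gg R_0$, larger than the degree of $f_*$, and put $\sigma=1/n$. For a small $\alpha_0>0$ define the analytic force
\[
f_0=f_*+\alpha_0A\sum_{|p|>n}\fa(p)\frac{ip^\perp}{|p|}e^{ip\cdot x},\qquad \fa(p)=e^{-\sigma|p|}|p|^{-3}.
\]

\begin{lemma}\label{base}
Let $u$ be on the attractor for $f$. The equation $u^0=P_nu+(I-P_n)A^{-1}f_0+\frac12\cI(u^0,u^0)$ has a solution with $\|u^0\|_\sigma\le10R_0$, and
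\begin{equation}\label{two}
\hat u^0(p,t)=\alpha_0\fa(p)\,ip^\perp/|p|+O(\fa(p)/|p|)
\end{equation}
uniformly in $f$, $u$ and $t$.
\end{lemma}
\begin{proof}
The right side is a contraction of that ball, since $\|P_nu\|_\sigma\le3R_0$. Let $\|v\|_*=\sup|\hat v(p,t)|/\fa(p)$. In each term of a convolution one frequency is at least $|p|/2$. Hence the $p$-th coefficient of $\cI(v,v)$ is at most $C\fa(p)|p|^{-1}\|v\|_*\|v\|_\sigma$, and it vanishes for $|p|\le n$. The iterates thus stay bounded in $\|\cdot\|_*$, and \eqref{two} follows.
\end{proof}

Given $u_1,u_2$ on the attractor, let $\bar u$ be $(u_1^0+u_2^0)/2$ truncated to $|p|\le C_0\log N$, with $C_0=4/\sigma$. For a primitive $q\in\Z^2$ in this range, use orthonormal coordinates $(x_1,x_2)$ with first axis along $q$, and put $y=|q|x_2$ and $\fa_q=\fa(q)$. The modes of $\bar u$ perpendicular to $q$ form a shear flow $(U(t,y),0)$, which is $2\pi$-periodic in $y$.

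By \eqref{two}, the functions $U(t,\cdot)/\fa_q$ lie in a compact family of nonconstant analytic functions. So they have bounded order of vanishing. For every real $b$, the function $U/\fa_q+b$ changes sign at most $C$ times, and
\begin{equation}\label{type}
\int_I|U/\fa_q+b|\,dy\ge c|I|^{1/c_0}\qquad\text{for intervals with }|I|\le1,
\end{equation}
with some $c_0\in(0,1/4]$.

\subsection{A model system}

Let $h$ be real, smooth and $2\pi$-periodic, with at most $C$ sign changes, $|h|\le N$ and $|h'|\le s$, where $1\le s\le N$. Put $h_0=\oint h$. We study the periodic problem
\begin{equation}\label{model}
z'=\begin{pmatrix}h+i\kappa_1+e_1(y)&\ve\\ \ve&-h+i\kappa_2+e_2(y)\end{pmatrix}z+F,\qquad\kappa_1,\kappa_2\in\R .
\end{equation}
By monotonicity, each equation $\psi_\pm'=2h\mp2\ve\sinh\psi_\pm$ has one periodic solution, and $|\psi_\pm|\le L+C\log N$. Put
\[
\Lambda_\pm=\ve\cosh\psi_\pm,\qquad \Lambda=(\Lambda_++\Lambda_-)/2,\qquad\psi=\psi[h]=(\psi_++\psi_-)/2 .
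\]
When $\kappa_j=e_j=F=0$, the system has the solutions $(e^{\psi_\pm/2},\pm e^{-\psi_\pm/2})\exp(\pm\int\Lambda_\pm)$. Hence $\oint\Lambda_+=\oint\Lambda_-=:\Gamma\ge|h_0|$, and the monodromy has trace $2\cosh\Gamma$. We say that $h$ has \emph{cavity length} $\ell\le1$ if $\int_I\Lambda_\pm\ge1$ whenever $|I|=\ell$.

\begin{lemma}\label{wt}
\begin{enumerate}
\item $\ve e^{|\psi|}\le C\sqrt s$ and $\ve\cosh\psi\le\Lambda$.
\item $\int_I|h|\le\int_I\Lambda_\pm+CL$ if $|I|\le2\pi$. If $h$ changes sign at most twice, then $\oint|h|\le\Gamma+2L+C\log N$.
\item $\psi[-h]=-\psi[h]$, and $\psi=0$ for constant $h$. Under a variation $\dot h$ one has $|\dot\psi|\le\|\dot h\|_{L^1}$. Also $|\dot\psi|\le CL$ if $\dot h=h$, and $|\dot\psi|\le C\ell\|\dot h\|_{L^\infty}$ if $h$ has cavity length $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The second bound is convexity. The functions $r_\pm=\ve e^{\psi_\pm}$ solve $r_\pm'=2hr_\pm\mp(r_\pm^2-\ve^2)$. Riccati comparison on intervals of length $s^{-1/2}$ gives $r_\pm\le C(|h|+\sqrt s)$. Suppose $b=h(y)\ge2\sqrt s$. Then $r_-'\ge br_--\ve^2$ on $[y,y+b/2s]$, so $r_-(y)\le Cbe^{-b^2/2s}+\ve^2$. If $h(y)\le-2\sqrt s$, the same holds for $r_+$, by integrating to the left. In all cases $\ve^2e^{2\psi}=r_+r_-\le Cs$. Replacing $h$ by $-h$ bounds $-\psi$.

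(ii) Integrate $h=\psi_\pm'/2\pm\ve\sinh\psi_\pm$ between the sign changes.

(iii) The first claims are immediate. Linearization gives
\[
\dot\psi(y)=\frac1{1-e^{-2\Gamma}}\int_y^{y+2\pi}\Big(e^{-2\int_{y'}^{y+2\pi}\Lambda_+}-e^{-2\int_y^{y'}\Lambda_-}\Big)\dot h(y')\,dy' .
\]
Both exponentials lie in $[e^{-2\Gamma},1]$, so the kernel is at most $1$ in modulus. With (ii), this settles the case $\Gamma\le1$. If $\Gamma\ge1$, cut the circle into intervals on which $\int\Lambda_\pm=1$, and use (ii) on each.
\end{proof}

Put $\|z\|=\oint(e^{-\psi}|z_1|^2+e^{\psi}|z_2|^2)^{1/2}$, and let $\Psi$ be the mean-zero primitive of $h-h_0/2\pi$.

\begin{lemma}\label{green}
In each of the following cases the periodic problem is uniquely solvable.
\begin{enumerate}
\item Let $\kappa_1\kappa_2>0$, $|\kappa_j|\le0.6$, $|\kappa_1-\kappa_2|\le0.1$ and $\|e_j\|_{L^1}\le c$. Let $\oint e_j$ be real and at most $c|h_0|$ in modulus. Then
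\[
\|z\|\le C\|F\|/\min|\kappa_j|,\qquad\|\Lambda z\|\le C\big(\max|\kappa_j|/\min|\kappa_j|\big)^{1/2}\|F\| .
\]
\item Let $h$ have cavity length $\ell\le c$, and $|\kappa_j|+|e_j|\le c/\ell$. Then $\|z\|\le C\ell\|F\|$ and $\|z'\|\le CL\|F\|$.
\item Let $\Gamma\ge L/100$, $|\kappa_1-\kappa_2|\le\frac12-b$ with $b\ge1/N$, $\oint e_j=0$ and $\|e_j\|_{L^1}\le cb$. Then $\|z\|\le C\|F\|/b$.
\item Consider instead the scalar equation $z'=(h+i\kappa+e)z+F$, with $0<|\kappa|\le0.6$, $\oint e=0$ and $\|e\|_{L^1}\le1$. Then $\|e^{-\varphi}z\|_{L^1}\le C|\kappa|^{-1}\|e^{-\varphi}F\|_{L^1}$ for $\varphi=\Psi$. If $s\le L^{0.6}$, this holds for every convex combination $\varphi$ of $\Psi$ and $\psi/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the variables $(e^{-\psi/2}z_1,e^{\psi/2}z_2)$, and for $e_j=0$, the Hermitian part of the matrix has eigenvalues $\pm((h-\psi'/2)^2+\ve^2\cosh^2\psi)^{1/2}=\pm\Lambda$. So, if $\|e_j\|_{L^1}\le1$, the propagator in these variables obeys $|T(y,y')|\le C\exp|\int_{y'}^y\Lambda|$ for $|y-y'|\le2\pi$. Let $T=T(y'+2\pi,y')$. For $y'<y<y'+2\pi$, the Green function is
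\begin{equation}\label{G}
G(y,y')=T(y,y')(1-T)^{-1}=\frac{T(y,y')-\det T\cdot T(y,y'+2\pi)}{\det(1-T)} .
\end{equation}

Let $\alpha_1,\alpha_2$ be the integrals of the diagonal entries in \eqref{model}. Expansion in powers of $\ve$ gives $\operatorname{tr}T=e^{\alpha_1}+e^{\alpha_2}+\Sigma$, where $\Sigma$ is a sum over the paths that switch between the two components. Thus
\[
-e^{-(\alpha_1+\alpha_2)/2}\det(1-T)=2\cosh\tfrac{\alpha_1-\alpha_2}2-2\cosh\tfrac{\alpha_1+\alpha_2}2+e^{-(\alpha_1+\alpha_2)/2}\Sigma .
\]
For $\kappa_j=e_j=0$, all path weights are positive and their sum is $2\cosh\Gamma-2\cosh h_0$. In general, each path enters the last term with an extra factor of modulus at least $1/2$ and argument at most $\pi|\kappa_1-\kappa_2|+C\sum\|e_j\|_{L^1}$.

In case (i), the first two terms have real part at least $4\sin\pi\kappa_1\sin\pi\kappa_2+c(\cosh h_0-1)$. Therefore
\[
|\det(1-T)|\ge c(\kappa_1\kappa_2+\cosh\Gamma-1).
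\]
If $\Gamma\ge1$, then \eqref{G} gives
\begin{equation}\label{Gdec}
|G(y,y')|\le C\Big(e^{-\int_{y'}^y\Lambda}+e^{-\int_y^{y'+2\pi}\Lambda}\Big).
\end{equation}
If $\Gamma\le1$, a bounded diagonal conjugation removes the mean-zero parts of the $e_j$. Then $|1-T|\le C(\Gamma+\max|\kappa_j|)$, so $|G|\le C(\Gamma+\max|\kappa_j|)/(\Gamma^2+\kappa_1\kappa_2)$. Integration in $y$ proves (i).

In case (iii), the real part is at least $cb\cosh\Gamma-2$. So \eqref{Gdec} holds with $C/b$.

For (ii), start from $\kappa_1=\kappa_2=1/2$ and $e_j=0$. By \eqref{Gdec} and Lemma \ref{wt}(ii), $\|z\|\le C\ell\|F\|$ and $\|(\Lambda+|h|)z\|\le CL\|F\|$. A Neumann series gives the general case, and the equation bounds $z'$.

For (iv), it suffices that $h-\varphi'$ have one sign, up to an $L^1$ error of size $1$. This is clear for $\Psi$. For $\psi/2$ we use $|h-\psi'/2|\le\Lambda$ and $\Gamma\le|h_0|+1$. The last inequality holds because conjugation by $\operatorname{diag}(e^\Psi,e^{-\Psi})$ leaves off-diagonal entries of size at most $\ve^{1/2}$.
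\end{proof}

\section{The choice of the force}\label{s4}

\subsection{Zones and channels}

To each primitive $q$ with $|q|\le C_0\log N$ we attach a \emph{zone}, a cone of frequencies around $q$. The zone is \emph{main} if $\fa_q>N^{-1/2+\gamma}$, and then its half-angle is $3\theta_0$. Otherwise it is \emph{minor}, and its half-angle is $N^{-1/2+\gamma}$. The zones are disjoint. In a zone we use the coordinates attached to $q$, and put
\[
\eta(k)=|k_2|+\eta_0,\qquad\theta(k)=\eta(k)/N,\qquad s(k)=1+\fa_q/\theta(k).
\]
The lattice is the union of the \emph{lines} $k_1=l/|q|$, $l\in\Z$. On each line its points are $|q|$ apart.

Let $\lambda_0\in[N^2,2N^2]$, $\lambda=\lambda_0+\mu$ and $\xi_k=|k|^2-\lambda$. A lattice point is \emph{exceptional} if $|\xi_k|\le\mu$. A \emph{channel} is a point $(k_1,\eta)$ of a zone at which a line meets the circle $|k|^2=\lambda_0$. It is upper or lower according to the sign of $\eta$.

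In a main zone, cut the range of angles $[\fa_qL^{-2},\theta_0]$ into arcs of relative length $\asymp L^{-20}$. Such an arc and its reflection in the axis form a \emph{block}. Channels at smaller angles are called \emph{inner}.

\begin{lemma}\label{arith}
One can choose $\lambda_0$ with the following properties.
\begin{enumerate}
\item $|\lambda_0-l^2/|q|^2|\ge4\eta_0^2$ for all zones and all $l$. Each lattice point $k$ in a zone, with $|k|\asymp N$, has $||k|^2-\lambda_0|\ge1/(L\theta(k))$.
\item Let an arc of a block have length $\alpha$, and let $L^{50}/\alpha\le\Xi\le NL$. For each sign, there are $(1\pm0.01)\alpha\Xi/2$ lattice points with direction in the arc and $0\le\pm(|k|^2-\lambda_0)\le\Xi$.
\item There are at most $L\mu$ exceptional points $d$. Each has a vector $p_d\in\Z^2$ with $Q\le|p_d|\le2Q$ and $|d\cdot p_d|\le Q^2/50$. If $|\xi_k|\le\mu^2$ and $0<|k'-k|\le N^{0.55}$, then $|\xi_{k'}|>N^{0.41}$.
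\item For channels of a minor zone, $\dist(2\eta/|q|,\frac12+\Z)\ge2N^{-3\gamma}$. With $R_1=N^{1/2-20\gamma}$, any three of them satisfy $|\eta'-2\eta-\eta''|\ge10R_1$, unless $\eta'=\eta=-\eta''$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show that each property excludes a set of $\lambda_0$ of measure $o(N^2)$. For (i), add the lengths of the forbidden intervals.

(ii) We estimate a variance, in the spirit of \cite{BL}. Let $b(k)$ be a smooth cutoff to the arc and to $|k|\asymp N$, and let $\chi$ be a smooth bump. Let $\mathcal E(\lambda_0)$ be the sum of $b(k)\chi((|k|^2-\lambda_0)/\Xi)$ over $\Z^2$, minus its integral. The formulas of Plancherel and Poisson give
\[
\int|\mathcal E|^2=C\Xi^2\int|\hat\chi(\Xi t)|^2|\Theta(t)|^2dt,\qquad
\Theta(t)=\frac Ct\sum_{m\ne0}e^{-i\pi^2|m|^2/t}\,b_t(\pi m/t),
\]
where $b_t=e^{i\Delta/4t}b$. The ranges $|t|\le c/N$ and $|t|\ge L/\Xi$ contribute $O(N^{-10})$, by nonstationary phase and by the decay of $\hat\chi$. Between them $(\alpha N)^2|t|\ge N^\gamma$. So $b_t$ obeys the derivative bounds of $b$, and is negligible away from its support.

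Put $v=1/|t|\ge\Xi/L$. At most $C(\alpha N^2/v^2+N/v)$ terms matter, and their amplitudes have bounded derivatives in $v$. Each value of $|m|^2$ occurs $N^{o(1)}$ times. Parseval's inequality on unit intervals of $v$ bounds the remaining integral of $|\Theta|^2$ by $L^2(\alpha N^2/\Xi+N)$. The relative variance is thus at most
\[
CL^2\big((\alpha\Xi)^{-1}+(\alpha^2N)^{-1}\big)\le L^{-47}.
\]
There are at most $L^{21}$ choices of an arc and of $\Xi$ in a fine geometric sequence. Chebyshev's inequality and approximation of the sharp cutoffs finish the proof.

(iii) The first claim is Markov's inequality. For $p\ne0$, a condition $|k\cdot p-b|\le\Xi$ holds for at most $CN(\Xi+\gcd p)/|p|$ points with $|k|\le2N$.

Hence $O(N^{2-3\beta})$ points satisfy $|k\cdot p|\le10N/Q$ for some $0<|p|\le10^3N/Q^2$. We exclude the $\lambda_0$ that make one of them exceptional. Minkowski's theorem gives $p\ne0$ with $|p|\le Q$ and $|d\cdot p|\le10N/Q$. Now $|p|>10^3N/Q^2$, and a multiple of $p$ serves as $p_d$.

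Likewise, $O(N^{1.96})$ pairs satisfy $0<|k'-k|\le N^{0.55}$ and $||k'|^2-|k|^2|\le2N^{0.41}$. Each excludes an interval of length $2\mu^2$.

(iv) There are $\lesssim N^{2\gamma}$ such channels. On each line the first condition fails for a proportion $O(N^{-3\gamma})$ of the admissible $\lambda_0$. If the second fails, the product of the four numbers $\eta'\pm2\eta\pm\eta''$ is $\lesssim N^{2-17\gamma}$. This product is
\[
(\eta'^2-\eta''^2)^2+8\eta^2(l'^2+l''^2-2l^2)/|q|^2 .
\]
If $l'+l''=2l$ and $l'\ne l''$, it is $\gtrsim N^2$. The case $l=l'=l''$ follows from (i). If $l'+l''\ne2l$, the product is affine in $\lambda_0$ with slope $\gtrsim N$. There are $\lesssim N^{1+4\gamma}$ triples of lines, so the excluded measure is $\lesssim N^{2-13\gamma}$.
\end{proof}

\subsection{Mirrors}

We now pair upper with lower channels, and give each channel a \emph{carrier}, a neighboring lattice point $k$ on its line. Put $\tilde\xi_k=\xi_k+3\mu$ if $k$ is exceptional, and $\tilde\xi_k=\xi_k$ otherwise. Then $\tilde\xi_k$ has the sign of $|k|^2-\lambda_0$, and $|\tilde\xi_k|\asymp||k|^2-\lambda_0|+\mu$. The \emph{detuning} of the channel is $\kappa=-\tilde\xi_k/(2|q|\eta)$.

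\emph{Blocks.} Order the upper channels by their height above the next lattice point below them. Order the lower channels in the same way, and pair the two lists in order. Take both carriers below the channels if the upper height is at most $|q|/2$, and both above otherwise.

By Lemma \ref{arith}(ii), the detunings of a pair satisfy the hypotheses on $\kappa_j$ in Lemma \ref{green}(i). They are comparable unless both carriers have $||k|^2-\lambda_0|\le L^{72}/\theta$. In that case their ratio is at most $L^{74}$, by Lemma \ref{arith}(i). It is bounded if also $\theta\ge L^{-74}$, since then both $|\tilde\xi_k|\asymp\mu$. Hence
\begin{equation}\label{ratio}
\max|\kappa_j|/\min|\kappa_j|\le C\min\{L^{74},\theta^{-1}\}.
\end{equation}

\emph{Inner channels} are paired with their reflections.

\emph{Minor zones.} Here $|q|\ge c\log N$. By \eqref{two}, $k_1U/(2|q|\eta)$ is a sinusoid of amplitude $s_\eta=\alpha_0\fa_q\sqrt\lambda/|q\eta|$, up to a relative error $o(1)$ in $C^1$. We pair a channel with its reflection if $s_\eta\ge0.51L$, and choose the carriers so that $|\kappa_1-\kappa_2|\le\frac12-N^{-3\gamma}$.

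All other carriers are nearest lattice points, and the remaining channels stay unpaired. The choices for $-q$ are the negatives of those for $q$.

A paired channel with carrier $k$, whose partner has carrier $k'$, defines the \emph{mirror} $K=k'-k$, of strength $m_K=2|q|\ve|\eta\eta'|^{1/2}\lesssim\ve|K|$.

\begin{lemma}\label{count}
Let $k$ lie in a zone with $|\xi_k|\le ND$, where $1\le D\le N^{1/2}$, and consider the mirrors of that zone.
\begin{enumerate}
\item If $|\xi_{k+K}|\le ND$, the channel defining $K$ satisfies $|\eta||k_2-\eta|\le CND$. There are $\lesssim D$ such mirrors.
\item If $k$ is a carrier, then $|\xi_{k+K}|\ge N\log^{-7}N$ for every $K$ other than its own mirror.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K=k''-k'$. Then $\xi_{k+K}-\xi_k=2K\cdot(k-k')+\xi_{k''}-\xi_{k'}$. If $k$ is on the circle, $K$ and $k-k'$ are nearly parallel chords. So this quantity has modulus $\asymp|\eta||k_2-\eta|$, up to a rounding error $\lesssim N\theta_0$. Radial projection reduces (i) to that case. Finally, $|\eta|\ge2\eta_0$, and the numbers $\eta^2$ for different lines are at least $N/|q|$ apart.
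\end{proof}

\subsection{The force}

Write $\mathbf e(p)=|p|^{-1}p^\perp\cos p\cdot x$. Let $g=\sum\alpha_d\mathbf e(p_d)$, with one term for each pair $\pm d$ of exceptional points. The amplitude $\alpha_d\asymp\mu^{1/2}Q/N$ is fixed by
\begin{equation}\label{shift}
\sum_{p=\pm p_d}\frac{|d\cdot\hat g(p)|^2}{|d+p|^2-|d|^2}=3\mu .
\end{equation}

For each pair $\pm q$ choose a lattice vector $p_q\perp q$ of length $M_q\lesssim N$. We take these lengths at least $20N$, and at least $20N$ apart. With one term for each pair $\pm K$ of mirrors of the zone, put
\[
Z=\sum_q\Big(\ve^{0.45}\mathbf e(p_q)+\ve^{0.55}\sum_Kb_K\mathbf e(p_q+K)\Big),\qquad
\ve b_K\frac{\lambda(\lambda-M_q^2)}{2M_q^2(\lambda+M_q^2)}=m_K .
\]
Our force is
\begin{equation}\label{force}
f=f_0+Ag+AZ+B(Z,Z).
\end{equation}
It is analytic, and $\|f-f_0\|_{H^{-\varsigma}}\le CL\mu^{3/2}Q^{3-\varsigma}/N\to0$.

Let $\mathcal C$ denote the functions $b_1+N^{-0.65}b_2$ with $\|b_1\|_c+\|b_2\|_{c/Q}\lesssim1$.

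\begin{lemma}\label{struct}
The mean $u$ of two solutions on the attractor for \eqref{force} is
\[
u=u^\flat+u^{(1)}+u^{(2)}+O(\ve^{1.3})\quad\text{in }\|\cdot\|_{1/N^2},\qquad u^\flat=\bar u+g+g'+r .
\]
Here $\|r\|_{1/Q}\le N^{-1.2}$, and $g'$ is a sum of terms of size $O(\alpha_d/Q)$ with frequencies within $C_0\log N$ of $\pm p_d$.

The terms $u^{(1)}$ and $u^{(2)}$ are linear and quadratic in $Z$. A wave $be^{ip\cdot x}$ of $Z$ contributes $e^{ip\cdot x}(b+|b|N^{-1}\mathcal C)$ to $u^{(1)}$. Two waves contribute to $u^{(2)}$ the factor $|bb'|e^{i(p+p')\cdot x}$ times a function with $\|\cdot\|_{c/Q}\le N^C$. This function lies in $(N|K|)^{-1}\mathcal C$ when $p+p'$ is a mirror $K$ and $\pm p$ or $\pm p'$ is $p_q$.
\end{lemma}
\begin{proof}
We treat each solution separately, and then average. Equation \eqref{slave} reads
\[
u=P_nu+(I-P_n)A^{-1}f_0+g+Z+\tfrac12\big(\cI(u,u)-\cI(Z,Z)\big).
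\]
Keep $P_nu$ fixed, and let $u^\flat$ be the solution for $Z=0$. Put $g'=\cI(\bar u,g)$, where for the moment $\bar u$ is the truncation of $u^0$. The residual of $\bar u+g+g'$ consists of the truncation error, $\cI(\bar u,g')$ and terms quadratic in $g,g'$. Since $\sum\alpha_d\le N^{-0.66}$, it is at most $N^{-1.3}$. The contraction principle bounds $r$.

The fixed point is analytic in $Z$. With $\mathcal R=(1-\cI(u^\flat,\cdot))^{-1}$,
\[
u^{(1)}=\mathcal RZ,\qquad u^{(2)}=\tfrac12\mathcal R\big(\cI(\mathcal RZ,\mathcal RZ)-\cI(Z,Z)\big).
\]
Now expand $\mathcal R$. We have $u^\flat\in\mathcal C$, and $\cI$ gains $1/|p|$ near the frequency $p$.
\end{proof}

\section{The linearized NSE}\label{s5}

We now verify Condition \ref{cond} for \eqref{force}. Put $\cP=\partial_t-\Delta-\lambda+\bar u\cdot\nabla$. For $\zeta=(\tau,k)\in\R\times\Z^2$ let
\[
e_\zeta=e^{i(\tau t+k\cdot x)},\qquad\Omega_\zeta=i\tau+\xi_k,\qquad D=D(\zeta)=1+|\Omega_\zeta|/N .
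\]

\subsection{Weights and packets}

Define the real function
\[
\Phi_k=\sum_p\frac{k\cdot\hat{\bar u}(p,t)}{2ik\cdot p}\,e^{ip\cdot x},
\]
where the $p\perp q$ are omitted if $k$ lies in the zone of $q$. In a zone, $\Phi_k\lesssim1$ and $\Phi_k-\Phi_{k'}\lesssim|k-k'|/N$, also for derivatives and in a fixed complex strip. Outside the zones, $\Phi_k\lesssim L^{1/2}$. A direct computation gives
\begin{equation}\label{gauge}
\cP(e^{\Phi_k}\sa e_\zeta)=e^{\Phi_k}e_\zeta\big[(\Omega+\partial_t-2ik\cdot\nabla-\Delta)\sa+b\cdot\nabla\sa+b_0\sa\big].
\end{equation}
In a zone, $\Omega=\Omega_\zeta+ik_1U$ and $b,b_0\lesssim1$. Outside the zones, $\Omega=\Omega_\zeta$ and $b,b_0\lesssim L$.

In a zone let $h_\zeta=(\tau+\sqrt\lambda\,U)/(2|q|k_2)$. By \eqref{type} and Lemma \ref{wt}(ii), it has cavity length
\begin{equation}\label{cav}
\ell\lesssim(L/s)^{c_0}\qquad\text{when }s=s(k)\gtrsim L^2 .
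\end{equation}

The weight is $\phi(t,x,\zeta)=\chi(D)(\Phi_k+\varphi)$. The linear cutoff $\chi$ is $1$ for $D\le N^{0.34}$ and $0$ for $D\ge2N^{0.34}$, and $\varphi$ is as follows.
\begin{itemize}
\item Outside the zones, $\varphi=0$.
\item In a main zone, $\varphi=\psi[h_\zeta]/2$ for $|k_2|\ge\eta_0$ and angles up to $2\theta_0$. We interpolate linearly to $0$ at $|k_2|=\eta_0/2$, and to $\Psi[h_\zeta]$ at the edge of the zone.
\item In a minor zone, if $k_2$ is within $R_1$ of a channel, $\varphi$ is $\psi[h_\zeta]/2$ when the channel is paired and $\Psi[h_\zeta]$ when it is not. It is cut off linearly to $0$ at distance $2R_1$.
\end{itemize}

The \emph{width} $W(\zeta)$ is $L^3$ outside the zones and $N^{5\gamma}$ in minor zones. In main zones it is $L^3s(k)^{(1-c_0)\chi(D/3)}$. Note that $\theta s\le C$, $\theta W\le CL^3$ and $W/\eta(k)\le N^{-c_0/3}$.

Lemma \ref{wt} and \eqref{cav} give three properties of these objects.
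\begin{enumerate}[label=(W\arabic*)]
\item $|\phi|\le0.52L$. The Lipschitz constant of $\phi$ is at most $W$ in $(t,x_2)$, and at most $L^3$ in $x_1$.
\item $\phi$ and $\log W$ change by $O(1)$ when $\zeta$ moves by at most $N^{1/2-c_0/4}$ and $D$ by at most $N^{0.336}$. The only exception is that $W$ jumps at the edges of zones, by a factor at most $L$ (main) or $N^{5\gamma}$ (minor).
\item $\psi[h_\zeta]$ changes by $O(1)$ when $k_2$ is multiplied by $1+O(1/L)$, or $\sqrt\lambda$ is replaced by $k_1$.
\end{enumerate}

A \emph{packet} at $\zeta$ is a function $v=\sa e_\zeta$ with finite \emph{size}
\[
[v]=W\sup_{\mathbf s}\big\|e^{-\phi(\cdot,\zeta)}\sa(\cdot+i\mathbf s)\big\|_{L^1(\R\times\mathbb T^2)} .
\]
Here $\sa$ is holomorphic, and the supremum is over imaginary shifts of at most $1/W$ in $t,x_2$ and at most $L^{-3}$ in $x_1$. An \emph{atom} is a packet of size at most $1$. Let $X$ be the space of sums $\sum c_jv_j$ of atoms, normed by $\inf\sum|c_j|$.

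In the constructions below the radii of holomorphy shrink by powers of $\log N$, a bounded number of times. We keep the letter $W$ for the current inverse radius. A term is \emph{negligible} if its norm in $X$ is at most $\ve^{0.01}$. By (W1), any operator whose norm is $\ve^{1.06}$ when $\phi$ is replaced by $0$ is negligible.

\begin{lemma}\label{pack}
\begin{enumerate}
\item A packet with shrunken radii has $\|v\|_X\le L^C[v]$. If its size is computed with another width $W'$, where $W'\le N^{1/2-c_0/3}$ and $\theta W'\le N^{1/4}$, there is the additional \emph{cost} $\max\{W/W',W'/W\}$.
\item Let a Fourier multiplier $m$ be bounded by $N^C$, and holomorphic and bounded by $1$ within distance $N/10$ of $\zeta$. Then $mv-m(\zeta)v$ is a packet of size at most $L^CW[v]/N$, up to a negligible term.
\item Suppose $|\Omega_\zeta|\ge NL^4+L\eta(k)W$, the last term being omitted outside the zones. For a packet $F$ there is a packet $v$ with $[v]\le C[F]/|\Omega_\zeta|$ and $[\cP v-F]\le N^{-20}[F]$.
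\end{enumerate}
\end{lemma}
\begin{proof}
(i) Decompose $v$ by Gaussian Fourier multipliers of the nominal widths. Shifting the contour and using (W1), we see that the pieces decay exponentially with their distance from $\zeta$, measured in the widths of $v$. Beyond $L^2$ widths they are negligible. The others number at most $L^C(1+W'/W)^2$, and (W2) applies to them.

(ii) Expand $m$ to order $L$ and use Cauchy's estimates.

(iii) Take $20\log N$ terms of the Neumann series around $\Omega_\zeta$, halving the radii in equal steps. Each application of $\cP-\Omega_\zeta$ costs $\lesssim NL^3+\eta(k)W$.
\end{proof}

\subsection{The reduced operator}

Let $\Pi$ be the projection on $|k|\le3N$. On the complementary modes $\cD$ is inverted by a Neumann series with ratio $\lesssim1/N$. Let $\cD_\Pi$ be the Schur complement on the range of $\Pi$. From now on all functions are truncated by $\Pi$. This affects only packets with $D\ge N$, where $\phi=0$ and $\Pi$ has norm at most $N^{C\gamma}$.

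\begin{lemma}\label{red}
Up to a negligible operator, $\cD_\Pi=\cP+\cV+\cG$, with $\cG=\sum_K\cG_K$ and the following properties.
\begin{enumerate}
\item $\cV=(g+g')\cdot\nabla+\cV_1$ and $\|\cV\|_{X\to X}\le N^{0.337}$. On packets with $N/2\le|k|\le2N$, $\cV_1$ has norm at most $1$.
\item $\cG_K$ has unweighted norm at most $\ve N^C$. It shifts frequencies by $K+O(QL^2)$, up to a negligible term. For a packet $v$ in the zone of $K$ with $D\le3N^{0.34}$,
\begin{equation}\label{GK}
\cG_Kv=m_Ke^{iK\cdot x}\big(\omega_Kv+N^{-0.4}v'+N^{-1.1}v''\big),\qquad\omega_K-1\lesssim\theta(k)+|K|/N .
\end{equation}
Here $\omega_K$ is a constant, $v'$ is a packet at $\zeta$, and $v''$ is a sum of such packets shifted by at most $QL^2$. Both $v'$ and $v''$ are bounded by $v$, in any weight satisfying (W1).
\end{enumerate}
After reversing time, the transpose of $\cD_\Pi$ has the same form, with $\bar u,g,g'$ replaced by their time reversals with a minus sign.
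\end{lemma}
\begin{proof}
Expand the Schur complement in $Z$, using Lemma \ref{struct}. The order zero is $\cP+\cV$. Here $\cV_1$ contains $r\cdot\nabla$, the second term of $\cB(u^\flat)$, and a term of norm at most $N^{C\gamma}$ localized near $|k|=3N$. Since $N\sum\alpha_d\le CL\mu^{3/2}Q$, (i) follows from (W2) and Lemma \ref{pack}.

The order one is negligible, since $Z$ has no frequencies below $19N$. The orders three and higher have size $\ve^{1.3}$. Away from $|k|=3N$, the order two is
\[
\Pi\cB(u^{(2)})\Pi-\Pi\cB(u^{(1)})\mathcal E\cB(u^{(1)})\Pi,
\]
where $\mathcal E$ is the high-mode inverse for $Z=0$. We sort it by pairs of waves of $Z$.

Pairs of two waves of the second kind have size $\ve^{1.1}N^C$. Pairs with total frequency above $10N$ are removed by $\Pi$. The pairs $p_q,-p_q$ have size $\ve^{0.9}N^C$ and do not shift frequencies, so they are negligible by (W2). The remaining pairs have a mirror $K$ as total frequency, and define $\cG_K$.

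If $u^\flat$ is dropped, $\cG_K$ is $e^{iK\cdot x}$ times a rational multiplier. It is computed from
\[
\cB\Big(\frac{p^\perp}{|p|}e^{ip\cdot x}\Big)e^{ik\cdot x}=i\,\frac{k\cdot p^\perp}{|p|}\Big(1-\frac{|p|^2}{|k|^2}\Big)e^{i(k+p)\cdot x},
\]
as in \cite{MeS}. At $k=\pm\sqrt\lambda\,q/|q|$ and $\tau=0$, with $K$ set to $0$ in the formula, each of the two orders of the waves gives $\ve b_K\lambda(\lambda-M_q^2)/(4M_q^2(\lambda+M_q^2))$. Their sum is $m_K$. With Lemma \ref{pack}(ii), this gives $\omega_K$ and part of $v'$.

Every other term contains a function in $\mathcal C$ and has relative size $\lesssim1/|K|\lesssim N^{-1/2}$. The two parts of $\mathcal C$ contribute to $v'$ and $v''$. Transposition reverses the order of all factors and replaces $k$ by $-k-K$, so the same description holds.
\end{proof}

\subsection{The action of the mirrors}

Let $v$ be a packet at $\zeta$. We call $K$ \emph{relevant} if $k$ and $k+K$ lie in its zone and both have $D\le3N^{0.34}$. In a minor zone we also require $k_2$ and $k_2+K_2$ to be within $3R_1$ of the two channels joined by $K$.

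For any other $K$, we have $|\phi|\le L^{0.6}$ at $k$ or at $k+K$, so $\cG_Kv$ is negligible. Indeed, a mirror of another zone changes $\xi_k$ by $\gtrsim N\eta_0$, and in minor zones we use Lemma \ref{arith}(iv).

For relevant $K$, Lemma \ref{wt}(i) gives
\begin{equation}\label{mir}
\ve\exp\big(\phi(\cdot,\zeta)-\phi(\cdot,\zeta+K)\big)\lesssim\big(s(k)s(k+K)\big)^{1/4}.
\end{equation}
By convexity of the exponential, the cutoffs in $\phi$ do not spoil such bounds.

Let $\fg$ be the largest size of a relevant $m_Ke^{iK\cdot x}v$, including the cost of the change of width. We call $K$ \emph{near} if it is relevant and $|\Omega_{\zeta+K}|\le NL^4+L\eta(k+K)W$. The corresponding \emph{near term} is $m_Ke^{iK\cdot x}(\omega_Kv+N^{-0.4}v')$.

A function whose unweighted norm is $\ve N^C$ times that of $v$ is called \emph{secondary}. The image of a secondary function under $\cG$ is negligible.

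\begin{lemma}\label{mirror}
Let $\theta=\theta(k)$ and $s=s(k)$.
\begin{enumerate}
\item There is a secondary $v^*$ with $\|v^*\|_X\le L^CD\fg/N$, such that $\cG v+(\cP+\cG)v^*$ is the sum of the near terms, up to an error $N^{-0.7}\fg$ and a negligible term.
\item If $\theta\ge N^{-0.325}$, every relevant $K$ has $|k_2+K_2|=|k_2|(1+O(L^{-20}))$, and $\fg\lesssim N\theta\sqrt s\,[v]$. Otherwise $\fg\le L^CN^{0.975}s^{1/4}[v]$.
\item Let $D\ge L^5$. The near terms add up to a function of norm at most $N^{-0.05}ND[v]$, plus a sum of atoms located in $\{D\le L^7\}$ with total coefficient at most $L^C\theta^{1/2}ND[v]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Lemma \ref{count}, at most $N^{0.35}$ mirrors are relevant. This bounds the terms $v''$. Remove the other terms that are not near by Lemma \ref{pack}(iii). Dyadic use of Lemma \ref{count} gives $\sum1/|\Omega_{\zeta+K}|\lesssim D/N$ for them.

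(ii) Relevant mirrors have $|\eta||k_2-\eta|\le CN^{1.34}$. In the first case $k_2^2\gtrsim N^{1.35}$, so either $\eta/k_2$ or $\eta/k_2-1$ is $O(N^{-0.009})$. In the second case $|K|\lesssim N^{0.675}$, the cost is $\lesssim N^{0.175}$, and $s(k+K)\lesssim N^{1/2}$. Now use \eqref{mir}.

(iii) Suppose first that $\eta(k)^2\ge L^{30}ND$. Then $\eta(k+K)\asymp\eta(k)$ for near $K$. There are $\lesssim D$ near terms, each of size $\lesssim N\theta\sqrt s\,[v]\lesssim N\theta^{1/2}[v]$. Apply Lemma \ref{pack}(i).

Otherwise, near mirrors have $|K|\le L^C\sqrt{ND}$, and the cost is at most $L^C\sqrt D$. Consider those that join a channel to its reflection. They have $K_1=0$, their $K_2$ lie in two intervals of length $L^C\sqrt N$, and these are $L^{-C}\sqrt{N/D}$ apart. So there are at most $L^C\sqrt D$ of them. With $s\lesssim N^{1/2}$, they contribute at most $L^CN^{-1/4}D^{1/2}\cdot ND[v]$.

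A near mirror from a block can exist only if $\fa_q\le L^C\sqrt{D/N}$. Then $s\le L^C\sqrt D$ throughout the zone. These $\lesssim D$ mirrors contribute at most $L^CN^{-1/2}D^{5/4}\cdot ND[v]$. Since $D\le3N^{0.34}$, both bounds suffice.
\end{proof}

\subsection{Approximate inversion}

\begin{proposition}\label{shell}
Fix $j$, and let $\delta$ be small and $N$ large. For each atom $F$ with $D\le L^7$, there is $v$ with $\|v\|_X\le1$ and $\|\cD_\Pi v-F\|_X\le L^{-j}$.
\end{proposition}

\begin{proof}
We call an error \emph{small} if it is at most $N^{-c\gamma}$, with $c$ independent of $\delta$. Factors $L^C$ do not affect this notion.

Parts A--C treat $\cP+\cG$. There we add $3\mu$ to $\cP$ on certain pieces carried by exceptional points. Part D shows that $\cV$ supplies this addition.

\medskip\textbf{A. Outside the zones.} Expand $e^{-\Phi_k}F$ in spatial Fourier modes $k'$. Only $L^C$ of them matter. Divide each by $i\tau+\tilde\xi_{k'}$ and multiply by $e^{\Phi_k}$. The resulting piece has size at most $L^C/|\tilde\xi_{k'}|\le L^C/\mu$. By \eqref{gauge}, the error is $L^C$ times that size, so it is small. The mirror terms are negligible.

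\medskip\textbf{B. Main zones.} A \emph{line source} is a packet $e^{\Phi_k}\sa(t,y)e_\zeta$. Expanding $e^{-\Phi_k}F$ along the lines, we write $F$ as a sum of line sources of total size $L^C$, up to a small error. We show how to solve for a line source of size $1$, up to a small error and new line sources of total size at most $L^{-1/5}$.

On such functions, the bracket in \eqref{gauge} is
\begin{equation}\label{line}
(\Omega+\partial_t-2ik_2\partial_2-\partial_2^2)\sa,
\end{equation}
plus an error $\lesssim W$ times the size of the function. Write $\eta,\theta,s$ for the values at $k$.

\smallskip\emph{Step 1: elliptic sources.} These are the sources with $|\Omega|\ge\eta W\log^3N$ for all real $t,y$. Imaginary shifts change $\Omega$ by $\lesssim\eta s/W\le\eta WL^{-6}$. We invert \eqref{line} by a Neumann series, as in Lemma \ref{pack}(iii). The solution has size at most $C/\inf|\Omega|$, and the error is $\lesssim1/\eta$.

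\smallskip\emph{Step 2: resonant sources.} Otherwise $\xi_k\lesssim\eta W$ and $\tau\lesssim\eta W+N\fa_q$. By Lemma \ref{arith}(i), $k$ is within a distance $\lesssim W$ of a carrier on its line, and we move $k$ there.

Suppose the channel is paired. Let $k$ and $k'$ be the upper and lower carriers, and seek the solution as
\[
e^{\Phi_k}z_1e_{(\tau,k)}+ie^{\Phi_{k'}}z_2e_{(\tau,k')} .
\]
Keep the coupling $m_K$ between the two terms. In \eqref{line}, drop $\partial_t-\partial_2^2$, and replace $k_2$ by the height of the channel. In blocks, also replace $\xi_k$ by $\tilde\xi_k$.

Divide each equation by the coefficient of the derivative, and rescale $z_2$ by a constant close to $1$. For each $t$ we obtain \eqref{model}, with the detunings as $\kappa_j$, and with $h$ equal to $h_\zeta$ up to (W3). Imaginary shifts of $(t,y)$ add to $e_j$ mean-zero functions of size $\lesssim s/W$. There are three cases.

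(a) \emph{Blocks.} Here $s\lesssim L^2$ and $h\lesssim L^5$. The two heights agree to relative accuracy $L^{-20}$, and we put the discrepancy into $e_2$. So Lemma \ref{green}(i) applies. By \eqref{ratio}, both pieces have size at most $L^C/|\tilde\xi_k|$. The dropped terms are $L^C$ times that, so they are small.

(b) \emph{Inner channels.} Here $s\gtrsim L^2$, and Lemma \ref{green}(ii) applies by \eqref{cav}. The pieces have size $\lesssim1/\eta$, and their $y$-derivatives have size $\lesssim L/\eta$. The dropped terms are $\lesssim LW/\eta$, so they are small.

(c) \emph{Unpaired channels.} Here $s\lesssim L^{1/2}$. We use Lemma \ref{green}(iv), with the same outcome as in (a). The mirror terms are negligible.

\smallskip\emph{Step 3: the mirror terms.} Apply Lemma \ref{mirror}(i) to each piece from Steps 1 and 2. We claim that
\begin{equation}\label{gbound}
\fg\le L^CN^{0.65}.
\end{equation}

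In case (a), suppose $|k_2+K_2|=|k_2|(1+O(L^{-20}))$. By (W3) and Lemma \ref{wt}(i), the left side of \eqref{mir} is then $\lesssim\Lambda+\ve^{0.4}$. So Lemma \ref{green}(i) and \eqref{ratio} bound the size of the term by
\begin{equation}\label{nearb}
\lesssim\min\{L^{37},\theta^{-1/2}\}.
\end{equation}
This covers all near $K$, by Lemma \ref{count}, and all relevant $K$ if $\theta\ge N^{-0.325}$. For smaller $\theta$, the piece has size at most $L^C\theta$, by Lemma \ref{arith}(i). The pieces from Step 1 and case (b) have size $\lesssim1/\eta$. Now \eqref{gbound} follows from Lemma \ref{mirror}(ii).

Hence the errors in Lemma \ref{mirror}(i) are small, and $\|v^*\|_X\le L^CN^{-0.35}$.

It remains to treat the near terms. There are at most $L^C$ of them. In case (b) each has size $\lesssim\sqrt s\lesssim\theta^{-1/2}$, as in \eqref{nearb}. So the parts $N^{-0.4}v'$ are small.

We use that $\eta(k+K)\asymp\eta$ for near $K$. This can fail, by a factor $L^C$, only when $\eta^2\le NL^C$. In that case $s\ge N^{\gamma/2}$ and $\theta\le N^{-0.4}$. The new sources found below are then small, and we count them as errors.

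Expand $\omega_Ke^{\Phi_k-\Phi_{k+K}}$ along the lines. It is $1$ plus $\lesssim1$ terms of size $\lesssim\theta$, up to a small error. Every near term thus becomes a sum of line sources, at points $k''$ within a distance $\lesssim1$ of $k+K$. The term $1$ for the channel's own mirror was included in Step 2. We solve the elliptic ones among the others by Step 1. Their solutions are secondary, have size at most $L^CN^{-1/2}$, and leave small errors.

If the piece came from Step 1, the remaining terms are passed on as new sources. By Lemma \ref{count}, their number is $\lesssim1+\theta W+|\xi_k|/N$. Each has size $\lesssim\eta\sqrt s/\inf|\Omega|$. Their total size is therefore $\lesssim\sqrt s/W+\theta^{1/2}$.

Suppose the piece came from Step 2, and let $\sa$ be its amplitude. The terms with $|\xi_{k''}|\le N\log^{-8}N$ are $\lesssim1$ in number. By Lemma \ref{count}(ii), they all carry the factor $\theta$. We pass them on; their total size is $\lesssim\theta\cdot\theta^{-1/2}$.

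Any other non-elliptic term requires $\theta W\gtrsim1$, and hence $W\le L^C$ and $\theta\ge L^{-C}$. Its amplitude is $m_K\varrho\,\sa$, where $\varrho(t,y)\lesssim1$ is analytic in a fixed strip. We add the secondary line function at $k''$ with amplitude $\Upsilon\sa$, where
\[
\Upsilon=-\frac{m_K\varrho}{\xi_{k''}+i(\tau+k_1''U)-i(k_2''/k_2)(\tau+k_1U)} .
\]
The denominator has modulus at least $|\xi_{k''}|/2$. Apply \eqref{line}, and substitute for $\partial_2\sa$ from \eqref{model}. The term $m_K\varrho\,\sa$ cancels. Apart from small errors, what is left consists of two line sources:
\begin{itemize}
\item one with amplitude $\lesssim\eta(|\Upsilon|+|\partial_y\Upsilon|)|\sa|$, of size $\lesssim\theta^{-1/2}\eta/|\xi_{k''}|$;
\item $\Upsilon$ times the original source, of size $\lesssim\eta\sqrt s/|\xi_{k''}|$ by \eqref{mir}.
\end{itemize}
Lemma \ref{count} gives $\sum1/|\xi_{k''}|\lesssim1/N$. So their total size is $\lesssim\theta^{1/2}$.

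\smallskip\emph{Step 4: iteration.} We have $\theta\le CL^{-1/2}$ and $\sqrt s/W\le L^{-3}$. So the new sources have total size at most $L^{-1/5}$. They lie in $\{D\le L^6\}$, and their radii have shrunk only by a power of $\log N$. Lemma \ref{pack}(i) loses a fixed power of $L$. After a bounded number of rounds, the remaining sources therefore have norm at most $L^{-j-1}$ in $X$.

\medskip\textbf{C. Minor zones.} We repeat Part B, with $s\lesssim N^\gamma$, $W=N^{5\gamma}$ and $\theta\lesssim N^{-1/2+\gamma}$. Only a channel's own mirror is relevant.

For an unpaired channel we use Lemma \ref{green}(iv), and Lemma \ref{arith}(i) for the detuning. For a paired channel, $\oint|h|\ge4s_\eta(1-o(1))\ge2.03L$. So $\Gamma\ge L/100$ by Lemma \ref{wt}(ii), and Lemma \ref{green}(iii) applies with $b=N^{-3\gamma}$.

All pieces, and all errors in Steps 1 and 2, have size at most $N^{-1/2+C\gamma}$. The new sources have size $\lesssim\sqrt s/W+\theta N^{C\gamma}$, so they are small.

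\medskip\textbf{D. The operator $\cV$.} Call a piece \emph{large} if it comes from Part A or from cases (a), (c), and its carrier has $|\xi_k|\le N^{0.4}$. The other pieces have total norm at most $N^{-0.34}$. By Lemma \ref{red}(i), $\cV$ turns them into a small error.

Let $v$ be a large piece. Relative to its source, $[v]\le L^C/|\tilde\xi_k|$. We replace $v$ by $(1+Y)v$, with $Y$ as follows. Put $\Delta_p=|k+p|^2-|k|^2$ and $J=ik\cdot(g+g')$, and let
\[
Y_1=-\sum_{|\Delta_p|\ge N^{0.4}}\frac{\hat J(p,t)}{\Delta_p}e^{ip\cdot x}.
\]

By Lemma \ref{arith}(iii), $\Delta_{\pm p_d}\asymp Q^2$ if $k=\pm d$, and $|\Delta_{\pm p_d}|\ge N^{0.88}$ otherwise. So only frequencies of $g'$ can be omitted from $Y_1$. This happens only when $|\xi_k|>\mu^2$. The omitted coefficients add up to at most $CL\mu^{3/2}$, so they cause a small error.

If $k$ is not exceptional, then $JY_1=o(1)$, and we take $Y=Y_1$. If $k$ is exceptional, then $JY_1$ has mean $3\mu+o(1)$ by \eqref{shift}. Its other coefficients add up to at most $CL\mu^2$, and their frequencies have $|\Delta_p|\ge N^{0.4}$ by Lemma \ref{arith}(iii). We divide them by $-\Delta_p$ to form $Y_2$, and take $Y=Y_1+Y_2$.

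In both cases,
\[
(-\Delta-2ik\cdot\nabla)Y+J(1+Y)=\tilde\xi_k-\xi_k+o(1),
\]
apart from the omitted coefficients. Summing absolute values of Fourier coefficients, we have $Y\lesssim N^{-0.3}$ and $\partial_tY,\nabla Y\lesssim\mu^{1/2}$. Also $\cP v$ has size at most $L^C$. Hence
\[
(\cP+\cV)(1+Y)v=(\cP+\tilde\xi_k-\xi_k)v+O(L^C\mu^{-1/2})\quad\text{in }X .
\]
This is the addition assumed above, with a small error.

Finally, apply Lemma \ref{mirror}(i) to the packets $v_p=\hat Y(p,t)e^{ip\cdot x}v$. They are located at $D\le L^C+|\Delta_p|/N$. Only case (a) needs attention.

If $\theta\ge N^{-0.325}$, the proof of \eqref{nearb} gives $\fg\le L^C\sup_t|\hat Y(p,t)|$. There are at most $L^CD$ near terms. Since $\sum_pD\sup_t|\hat Y(p,t)|\le N^{-0.3}$, their total is small.

If $\theta\le N^{-0.325}$, then $k$ is at distance at least $N^{1-2\beta}$ from the exceptional points, by Lemma \ref{arith}(i). So $|\Delta_p|\asymp ND$, and $\sum_pND[v_p]\le L^CN^{0.337}\theta\le N^{0.013}$. By Lemma \ref{mirror}(iii), the near terms are small.

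In both cases Lemma \ref{mirror}(i),(ii) shows that the corrections $v_p^*$ have total norm at most $N^{-0.8}$. So $\cV v_p^*$ is small too. The proof is complete.
\end{proof}

\begin{theorem}\label{linear}
For large $N$, the force \eqref{force} satisfies Condition \ref{cond}.
\end{theorem}
\begin{proof}
We claim that every atom $F$ admits $v$ with $\|v\|_X\le1$ and $\|\cD_\Pi v-F\|_X\le1/4$. For $D\le L^7$ this is Proposition \ref{shell}. For $D\ge3N^{0.34}$, take $v=F/\Omega_\zeta$. The error from $\cP+\cV$ is at most $N^{C\gamma}/D$, and $\cG v$ is negligible.

In the remaining range, use Lemma \ref{pack}(iii), which gives $[v]\le C/(ND)$, and then Lemma \ref{mirror}. All errors are small, except for a sum of atoms with $D\le L^7$ and total coefficient at most $L^C$. We solve for these by Proposition \ref{shell}, with $j>C$. This proves the claim.

By iteration, $\cD_\Pi v=F$ has a solution $v\in X$ for every $F\in X$. The equation shows that $v$ and $\partial_tv$ are integrable.

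Let $w$ be a bounded solution of the transposed equation for $\cD$. Then $\Pi w$ solves the transposed equation for $\cD_\Pi$. Integration by parts gives $\int F\,\Pi w=0$ for all $F\in X$. Hence $\Pi w=0$, and then $w=0$.

By the last statement of Lemma \ref{red}, the same argument applies with $\cD$ and its transpose exchanged.
\end{proof}

\section{Inertial manifolds and applications}\label{s6}

\begin{theorem}\label{main}
There is an open set $\mathcal O\subset V'$ such that the NSE \eqref{fnse} have an inertial manifold for every $f\in\mathcal O$. The real-analytic elements of $\mathcal O$ are dense in $H^{-\varsigma}$ for every $\varsigma>0$. In particular, $\mathcal O\cap H^{-\varsigma}$ is open and dense in $H^{-\varsigma}$ for $0<\varsigma\le1$.
\end{theorem}
\begin{proof}
Take $\mathcal O$ from Proposition \ref{crit}. It suffices to approximate a trigonometric polynomial $f_*$ in $H^{-\varsigma}$ with $\varsigma<1/2$. Choose $\alpha_0$ small and then $N$ large. The force \eqref{force} is then as close to $f_*$ as we wish. It belongs to $\mathcal O$ by Theorem \ref{linear}.
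\end{proof}

The first application is finite-dimensional dynamics in the sense of Romanov \cite{Rom}.

\begin{corollary}
Let $f\in\mathcal O$. For all large $m$, one has $\|a-b\|_E\le2\|P_m(a-b)\|_E$ for $a,b\in\cA$. The projections of the solutions on $\cA$ solve a globally Lipschitz ordinary differential equation in $P_mH$.
\end{corollary}
\begin{proof}
The inequality is shown in Part B of Appendix \ref{app}. It makes $P_m(f-Au-B(u,u))$ a Lipschitz function of $P_mu$ on $P_m\cA$. Extend this function by Kirszbraun's theorem.
\end{proof}

The second is a counterpart of the decay estimates of \cite{CH}, with the rest state replaced by $\cM$.

\begin{corollary}
Let $f\in\mathcal O$ and $\|f_1(t)\|_{V'}\le F(t)$, where $F$ decreases to $0$ and $F(t/2)\le CF(t)$. Then every solution of the NSE with force $f+f_1(t)$ satisfies $\dist_E(u(t),\cM)=O(F(t))$.
\end{corollary}
\begin{proof}
Limits of time translates of $u$ are complete bounded solutions of \eqref{fnse}, so $u(t)$ approaches $\cA$. By \eqref{half} and Lipschitz dependence on the force, the distances $d_j$ at times $jT$ eventually obey $d_{j+1}\le d_j/2+CF(jT)$. Sum this recursion.
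\end{proof}

\appendix
\section{Appendix: proof of Proposition \ref{crit}}\label{app}

The construction follows the two steps of \cite{CLY,BC}, Whitney extension and graph transform, adapted to a parabolic semiflow. All norms are those of $E$.

\medskip\textbf{A. The dichotomy.} Let $T_j$ be the solution operator of \eqref{lin} from time $j$ to time $j+1$. It is compact, and depends continuously in norm on $u_1(j)$, $u_2(j)$ and $f$.

As in \cite{SS}, the map $(w_j)\mapsto(w_{j+1}-T_jw_j)$ is bounded below on $\ell^\infty$, uniformly in $u_1,u_2$. Otherwise a limit of translates would be a nonzero bounded solution. The same holds for the adjoint. The argument allows a convergent sequence of forces, so $\mathcal O$ is open.

The bound for the adjoint gives surjectivity on $\ell^1$. Together with the first bound and a weak limit, it gives invertibility on $\ell^\infty$. By \cite[Section 7.6]{He}, such invertibility implies an exponential dichotomy, and dichotomies persist under small changes of the coefficients.

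We obtain continuous invariant splittings $E=E^c_{a,b}\oplus E^s_{a,b}$ over $\cA\times\cA$, for \eqref{lin} without the term $\lambda w$. Solutions in $E^s$ decay at a rate $\lambda_+>\lambda$. Solutions in $E^c$ grow backward at a rate at most $\lambda_-<\lambda$. The dimension $n_*$ of $E^c$ is finite, and it is constant because $\cA$ is connected. Since $e^{\lambda t}(u_1-u_2)$ is bounded for $t\le0$, we have $a-b\in E^c_{a,b}$.

\medskip\textbf{B. Coordinates.} Fix a small $\vartheta>0$. Constants $C$ below do not depend on it. By compactness, $P_m$ is within $\vartheta$ of the identity on all $E^c_{a,b}$, for large $m$. So $P_m$ is bi-Lipschitz on $\cA$.

All limits of secants of $P_m\cA$ at $P_ma$ lie in the plane $P_mE^c_{a,a}$, which depends continuously on $a$. By Whitney's theorem \cite{BC}, a compact set with this property lies in a $C^1$ submanifold tangent to these planes.

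Approximate this submanifold by a smooth one, $\Sigma\subset P_mH$. Choose a smooth retraction $x(u)=x(P_mu)$ of a tube onto $\Sigma$, with affine fibers nearly parallel to $E^s$. Near each $a\in\cA$, its differential is within $C\vartheta$ of the projection on $E^c_{a,a}$. Put $y=u-x(u)$. The \emph{slope} of a pair of points is $|\delta y|/|\delta x|$.

The attractor is the graph of a section of slope $C\vartheta$. Extend it by Kirszbraun's theorem and project on the fibers. After shrinking $\Sigma$ to a compact neighborhood of $x(\cA)$, we get a section $\sigma_0$ of slope $C\vartheta$ whose graph contains $\cA$.

\medskip\textbf{C. A modified equation.} Let $\mathcal F(u)=f-Au-B(u,u)$. Let $\Xi(u)\in T_x\Sigma$ be the smooth field with $Dx(u)\Xi=Dx(u)\mathcal F$. Consider
\begin{equation}\label{mod}
u'=\mathcal F(u)-(1-\chi(x))\Xi(u)-\kappa(x)(y-\sigma_0(x)).
\end{equation}
The cutoff $\chi$ is $1$ near $x(\cA)$ and $0$ near $\partial\Sigma$. With $d=\dist(x,x(\cA))$, the function $\kappa\in[0,K_0]$ vanishes for small $d$, equals $K_0$ for $d\ge d_0$, and satisfies $d|\nabla\kappa|\le\vartheta$. A logarithmic cutoff achieves this. We choose $T$ large, then $\vartheta$ small, then $K_0$ large, then $d_0$ small.

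Follow a graph through $\cA$ on $[0,T]$, as long as its slope is at most $1$. On it $|y-\sigma_0|\le Cd$, and the equation for $x$ has a Lipschitz constant independent of $\kappa$. So an orbit either stays in $\{\kappa=K_0\}$, or stays as close as we wish to an orbit on $\cA$. Let $w$ be the difference between such an orbit and a nearby one.

In the second case, write $w=w_c+w_s$ according to the dichotomy for the mean of the two orbits, which exists by persistence. Equation \eqref{mod} adds the term $-\kappa w_s+O(\vartheta)(1+\kappa)|w|$ to the equation for $w$. In the Lyapunov norms of the dichotomy,
\begin{align*}
|w_s|'&\le-(\lambda_++\kappa)|w_s|+C\vartheta(1+\kappa)|w|,\\
|w_c|'&\ge-\lambda_-|w_c|-C\vartheta(1+\kappa)|w| .
\end{align*}
So the cone $|w_s|\le|w_c|$ is invariant. Inside it, the ratio $|w_s|/|w_c|$ decays exponentially down to $C\vartheta$. Outside it, $|w_s|$ decays at rate at least $\lambda$.

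In the first case, $|\delta x'|\le C_1|w|$, with $C_1$ independent of $K_0$. The nonlinearity is Lipschitz from $E$ to $V'$, so
\[
|\delta y(t)|\le e^{-K_0t}|\delta y(0)|+\int_0^te^{-K_0(t-r)}\big(C\vartheta K_0|\delta x|+C_1(t-r)^{-3/4}|w|\big)dr .
\]
For large $K_0$ this gives the same conclusions.

Hence there is $C_2$, independent of $T$ and $\vartheta$, with two properties.
\begin{itemize}
\item A slope $\rho\le1/C_2$ becomes at most $C_2(e^{-ct}\rho+\vartheta)$ at time $t\le T$.
\item If $\delta x(T)=0$, the initial slope exceeds $1/C_2$, and $|w(T)|\le C_2e^{-\lambda T}|w(0)|$.
\end{itemize}

\medskip\textbf{D. The manifold.} Consider the graphs through $\cA$ with slope at most $1/(2C_2)$. By the first property, their slopes stay below $1$ on $[0,T]$, and they return to this class at time $T$. They remain graphs over all of $\Sigma$, because the base maps form an isotopy of local homeomorphisms that fix a neighborhood of $\partial\Sigma$.

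By the second property, the time-$T$ graph transform is a contraction in the uniform norm. The class is convex, so it was enough to compare nearby graphs. The fixed point has slope $C\vartheta$. Its image at any time $t\le T$ is therefore in the class, and is again a fixed point. So the fixed point is invariant under \eqref{mod}.

Choose a positively invariant open neighborhood of $\cA$ on which \eqref{mod} coincides with the NSE. Let $\cM$ be the part of the invariant graph in it. This is a positively invariant Lipschitz submanifold of dimension $n_*$ that contains $\cA$.

Let $u$ be close to $\cA$, and let $v\in\cM$ have the same base point. Then $|u-v|\le2\dist(u,\cM)$, and $u-v$ is within angle $C\vartheta$ of $E^s$. So $|S(T)u-S(T)v|\le(Ce^{-\lambda T}+C_T\vartheta)|u-v|$, where $C_T$ does not depend on $\vartheta$. Consequently,
\begin{equation}\label{half}
\dist(S(T)u,\cM)\le\tfrac12\dist(u,\cM)\qquad\text{for $u$ near }\cA .
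\end{equation}
Every solution approaches $\cA$, so $\cM$ attracts it exponentially. \qed

\end{document}
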